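# Finite-time blow-up for the multi-species Shigesada–Kawasaki–Teramoto system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth positive solutions of the $n$-species Shigesada–Kawasaki–Teramoto (SKT) cross-diffusion system can blow up in finite time. This happens for every $n\ge16$, already in one space dimension, with all diffusion coefficients positive and with or without Lotka–Volterra terms. Given $p>1$, the coefficients can be chosen so that the $L^p$ norm of every species blows up.

## 1. Introduction

The SKT system [20] for $n$ population densities is
$$
\partial_tu_i=\Delta\Big[u_i\Big(d_i+\sum_ja_{ij}u_j\Big)\Big]+u_i\Big(r_i-\sum_jb_{ij}u_j\Big),\qquad i=1,\dots,n,\tag{1}
$$
with homogeneous Neumann conditions. Amann's theory [1] gives local smooth solutions. Whether they are always global is a long-standing question. The best previous results are as follows.

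* **Global smooth solutions.** For two species, Kim [13] treated one dimension with $d_1=d_2$ and no self-diffusion, and Yagi [23] treated the plane with dominant self-diffusion. Le [14] treated many species in the plane under strong ellipticity. The triangular two-species case was treated under various hypotheses in [16, 12, 3]. For triangular systems with many species, Bertolino [2] proved that a singularity forces an $L^p$ norm to blow up.
* **Global weak solutions.** These exist for two species [6]. For more species they exist under detailed balance or dominant self-diffusion [5, 15, 7], and for three species under a triangle condition [11].
* **Singularities.** These are known for specially constructed parabolic systems in dimension at least two [21, 19].

To my knowledge, no singular solution of (1) was known with competitive or zero reaction terms, for any $n$ or any dimension.

**Theorem 1.** *Let $n\ge16$ and $39/40\le\gamma<1$. There is a matrix $(a_{ij})$ with positive entries such that the following holds. For all $d_i\ge0$ and $r_i,b_{ij}\in\mathbb R$, the Neumann problem for (1) has a smooth positive solution on $[-1,1]\times[0,T)$, for some $T<\infty$, with*
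$$
C^{-1}\le\big(|x|+(T-t)^{1/(2+\gamma)}\big)^{\gamma}\,u_i(x,t)\le C,\qquad i=1,\dots,n.\tag{2}
$$

Thus $\|u_i(t)\|_{L^p}\to\infty$ for every $p\ge1/\gamma$. Since $\gamma$ may be arbitrarily close to $1$, the $L^1$ bound given by conservation of mass in the reaction-free system cannot be improved to any $L^p$ bound in general. Adding dummy variables gives blow-up on boxes and tori of every dimension.

The theorem disproves global regularity for the general $n$-species system. It does not decide the case $n\le15$, in particular the original two-species model, or the detailed-balance case.

Products of vectors are taken componentwise. Put $\Phi(u)=u\,(au)$ and $\langle y\rangle=(1+y^2)^{1/2}$. The main step is the construction of a self-similar profile.

**Theorem 2.** *For $n,\gamma$ as above, there are a matrix $a$ with positive entries and a smooth even $U:\mathbb R\to(0,\infty)^n$ with*
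$$
\Phi(U)''=\gamma U+yU'.\tag{3}
$$
*As $y\to\infty$, $y^\gamma U$ has a limit in $(0,\infty)^n$, and $(y\partial_y)^k(y^\gamma U)=O(y^{-2-\gamma})$ for all $k\ge1$.*

**Method.** Colli, Gilardi, Podio-Guidugli and Sprekels [8] handle a singular limit of a Cahn–Hilliard system by writing the equation for a product of the unknowns. They prove compactness of the product and then recover the factor by division, using positivity.

We apply this idea to the products $V_i=U_i(aU)_i$. They remain nearly constant across layers in which the factors degenerate, so we can prescribe very singular densities by division. They also provide the compactness in our fixed point argument.

Assembling a singularity from components with separate tasks is in the spirit of Tao [22]. The passage from Theorem 2 to Theorem 1 follows the finite-dimensional reduction of [4, 18], with dissipativity modulo a compact operator as in [17].

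## 2. The profile equations

Put $\theta=1-\gamma\le1/40$ and $\varpi(y)=\langle y\rangle^{-\gamma}$. We write (3) on $[0,\infty)$ as
$$
V'=yU-\theta M,\qquad M'=U,\qquad V=PU,\tag{4}
$$
with $P=aU$. We also use (4) with other continuous $P$; no derivative of $P$ or $U$ appears in it. We call $M(0)$ the *defect*. A solution of (3) extends evenly to $\mathbb R$ when all its defects vanish.

For a function $h$ comparable to $y^{-\gamma}$ on $[R,\infty)$, let $\omega_R(h)$ be the oscillation of $\log(y^\gamma h)$ there, and let $\omega_\infty=\lim_{R\to\infty}\omega_R$. A matrix is *positive stable* if its eigenvalues have positive real parts.

**Lemma 3 (division; compare [15]).** *Let $a_{ij},f_i\ge0$ and $a_{ii}+f_i>0$. Then $u\mapsto u(au+f)$ is a diffeomorphism of $(0,\infty)^n$ with positive stable derivative, and its inverse depends smoothly on $(a,f)$. The derivative is also positive stable if $n\ge3$, $f=0$, and $a$ has zero diagonal and positive off-diagonal entries.*

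*Proof.* Given $V$, let $T_i(u)$ be the positive root $t$ of
$$t\Big(a_{ii}t+\sum_{j\ne i}a_{ij}u_j+f_i\Big)=V_i.$$
Brouwer's theorem on $\prod_i[0,T_i(0)]$ gives a preimage of $V$.

Suppose $u\ne\tilde u$ are preimages, and let $\delta=\max_j|\log(u_j/\tilde u_j)|$, say with $u_i=e^\delta\tilde u_i$. Then $(au+f)_i>e^{-\delta}(a\tilde u+f)_i$, a contradiction.

With $P=au+f$, the derivative is similar to $\operatorname{diag}(P)(I+S)$, where $S_{ij}=a_{ij}u_j/P_i$. Gershgorin's theorem gives positive stability in the first case. In the second case it leaves only the eigenvalue $0$ to exclude. There $S$ is a primitive stochastic matrix, so $I+S$ is invertible. Smoothness follows from the implicit function theorem. ∎

**Lemma 4 (tail solutions).** *Suppose the derivative of $u\mapsto u(a^0u+\phi^0)$ at $c^0>0$ is positive stable. There are $\delta,R_0,C>0$ with the following property. Let $R\ge R_0$, $|a-a^0|\le\delta$, $|c-c^0|\le\delta$, and let $f$ be continuous with $|y^\gamma f-\phi^0|\le\delta$ on $[R,\infty)$. Then (4) with $P=aU+f$ has a positive solution on $[R,\infty)$, the tail solution of amplitude $c$, such that $\theta y^{-\theta}M\to c$ and*
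$$
|y^\gamma U(y)-c|\le C\Big(y^{-2-\gamma}+\sup_{s\ge y}|s^\gamma f(s)-\phi|\Big)\quad\text{whenever }|\phi-\phi^0|\le\delta.\tag{5}
$$
*It depends continuously on $(a,c,f)$ for locally uniform convergence. If $f=0$, it is the only solution with $y^\gamma U\to c$, and it satisfies the derivative bounds of Theorem 2.*

*Proof.* Put $W=y^{2\gamma}V$, $\mu=\theta y^{-\theta}M$ and $\Lambda=y^{2+\gamma}$. Then $y^\gamma U=\Psi(W,y^\gamma f)$, where $\Psi$ is the local inverse near $W^0=c^0(a^0c^0+\phi^0)$. System (4) becomes
$$
yW'=2\gamma W+\Lambda(\Psi-\mu),\qquad y\mu'=\theta(\Psi-\mu).
$$
For bounded $W$ satisfying the first equation, the second equation with $\mu(\infty)=c$ is equivalent to
$$
\mu=c+\theta W/\Lambda-\theta(2-\gamma)\int_y^\infty s^{-3-\gamma}W\,ds.
$$
Let $\mathcal B$ be the positive stable matrix $\partial_W\Psi$ at the base point, and put $\mathcal N=\Psi-\mu-\mathcal B(W-W^0)+2\gamma W/\Lambda$. We must solve
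$$
W(y)-W^0=-\int_y^\infty \exp\Big(-\mathcal B\,\frac{s^{2+\gamma}-y^{2+\gamma}}{2+\gamma}\Big)s^{1+\gamma}\mathcal N(s)\,ds.
$$
The integral operator is bounded in the sup norm. On the ball of radius $\varrho$ about $W^0$, the map $\mathcal N$ has Lipschitz constant $O(\varrho+\delta+R^{-2})$. At the centre it has size $O(\delta+R^{-2})$. The contraction principle therefore gives existence and local uniqueness.

The Picard iterates are continuous in the data by dominated convergence, and so is their uniform limit. The integral equation is unchanged if $W^0$ is replaced by $c(ac+\phi)$. Taking suprema over $[y,\infty)$ then gives (5).

Now let $f=0$. Any solution with $y^\gamma U\to c$ eventually lies in the ball, which proves uniqueness. With $\partial=y\partial_y$ we have
$$(\partial-2\gamma)(\partial-2\gamma-1)W=\Lambda\,\partial\Psi(W).$$
Suppose $\partial^jW=O(1/\Lambda)$ for $1\le j<k$. Then $X=\partial^kW$ satisfies $\partial X=\Lambda(\mathcal B+o(1))X+O(1)$. In a Lyapunov norm for $\mathcal B$, this gives $\partial|X|\ge c_1\Lambda|X|-C$ with $c_1>0$. By the first-order system, $X$ grows at most polynomially. Hence $|X|\le 2C/(c_1\Lambda)$ for large $y$, which completes the induction. ∎

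### The scalar linear equation

Let $P>0$ be a given continuous function on $[0,\infty)$ with $\omega_R(P)$ small, and put $k=R^\gamma P(R)$. The substitution $y=k^{1/(2+\gamma)}Y$ reduces (4) to Lemma 4 with $(a^0,\phi^0,c^0)=(0,1,1)$. The tail solution of amplitude $1$ satisfies
$$
|y^\gamma U-1|\le C\big(ky^{-2-\gamma}+\omega_y(P)\big)\quad\text{for }y\ge\max(R,R_0k^{1/(2+\gamma)}).\tag{6}
$$
It extends to $[0,\infty)$, where it may change sign. Up to a factor it is the only solution of polynomial growth, since Wronskians are multiples of $\exp\int y/P$.

Let $\varphi(y)$ be the continuous argument of $M+iV$ that lies in $(0,\pi/2)$ for large $y$. Put $\varphi[P]=\varphi(0)$; this depends continuously on $P$. By (4), $\varphi'<0$ whenever $\varphi\in\frac\pi2\mathbb Z$. Consequently:

* If $\varphi[P]=\pi/2$, then $M(0)=0$ and $V>0$.
* If $\varphi[P]=3\pi/2$, then $M(0)=0$, $V(0)<0$, and $V$ has exactly one zero, which is simple.

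**Lemma 5.** *Put $N=10/\theta$.*

*(a) If $0\le y_0<y_1<Ny_1<y_2$ and*
$$
\int_{y_0}^{y_1}\frac{y\,dy}P>1,\qquad\int_{y_1}^{Ny_1}\frac{y\,dy}P<1,\qquad y_1\int_{Ny_1}^{y_2}\frac{dy}P>1,\tag{7}
$$
*then $M$ has a zero in $[y_0,y_2]$.*

*(b) If $P\le2\nu$ everywhere and $P\ge\nu/2$ on $[0,\sqrt\nu]$, then $\varphi[P]<\pi/2$.*

*Proof.* (a) With $w=\exp(-\int_{y_1}^ys/P)$ we have $(PwM')'+\theta wM=0$. If $M$ has no zero, then every Lipschitz $\chi$ vanishing at $y_0$ and $y_2$ satisfies
$$
\int_{y_0}^{y_2}(Pw\chi'^2-\theta w\chi^2)=\int_{y_0}^{y_2} PwM^2\big((\chi/M)'\big)^2\ge0.
$$
Take $\chi=1$ on $[y_1,Ny_1]$, with $Pw\chi'$ constant on each remaining interval. Since $(1/w)'=y/(Pw)$, the integrals of $1/(Pw)$ over these two intervals are at least $1/(2y_1)$ and $1/y_1$. Thus $\int Pw\chi'^2\le3y_1$. But $\theta\int w\chi^2\ge\theta(N-1)y_1/e>3y_1$, a contradiction.

(b) The ratio $r=V/M=\tan\varphi$ tends to $0$ at infinity and solves $r'=r(y-r)/P-\theta$. Put $\varrho=\sqrt{\theta\nu}$. If $r=\varrho$ and $y\ge4\varrho$, then $r'>0$. So $0<r<\varrho$ on $[4\varrho,\infty)$. On $[0,4\varrho]$ we have $-r'\le9\theta$ as long as $r\le2\varrho$. Hence $r\le(1+36\theta)\varrho<2\varrho$ there. ∎

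### Fast species

For a species with very large diffusivity, the product $V$ is almost constant on bounded intervals, and the density is found by division.

**Lemma 6.** *There are $\delta_1,C_1>0$, depending only on $\gamma$, with the following property. Fix $R\ge1$ and $C_0$. Let $\alpha\ge0$, and let $p\in C[0,\infty)$ satisfy $|y^\gamma p-1|\le\delta_1$ for $y\ge R$. If $\alpha=0$, assume $p>0$. Let $\psi(y,v)$ be the positive root $u$ of $u(\alpha u+p(y))=v$, and put*
$$\mathfrak m=\int_0^R\psi(y,1)\,dy.$$
*Let $\ell$ be large in terms of $R$ and $C_0$, with $\mathfrak m\le C_0\ell$ and $\alpha\ell\le C_0$. Put $\kappa=\ell^{(2+\gamma)/(1+\gamma)}$. Then (4) with $P=\kappa(\alpha U+p)$ has a solution with $U,V>0$ on $[0,\infty)$, continuous in the data, such that, with $v=V/\kappa$:*

1. *On $[0,R]$, $C_1^{-1}\le v\le C_1$, and $v/v(0)\to1$ uniformly as $\ell\to\infty$.*
2. *$M(0)>0$ if $\ell\ge C_1\mathfrak m$, and $M(0)<0$ if $\ell\le\mathfrak m/C_1$.*
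3. *$C_1^{-1}\le y^\gamma U\le C_1\ell^{1-\theta/2}$ for $y\ge R$, and $\omega_\infty(U)\le C_1\omega_\infty(p)$.*

*Proof.* Put $L=\ell^{1/(1+\gamma)}$, $y=LY$, $U=L^\gamma\tilde U$ and $M=\ell\tilde M$. Then $(\tilde U,v,\tilde M)$ solves (4) with coefficient $\alpha L^{2\gamma}\tilde U+L^\gamma p(LY)$. Here $\alpha L^{2\gamma}\le C_0L^{-\theta}\to0$. Take the tail solution of amplitude $1$.

First consider the model coefficient $Y^{-\gamma}$, for which $v'=Y^{1+\gamma}v-\theta\tilde M$. At a critical point $Y>0$ with $v>0$, we have $v''=2\gamma Y^\gamma v>0$. Since $v$ is positive near infinity and tends to $0$, it is positive and strictly decreasing on $[0,\infty)$. So $\tilde M(0)\ge0$. Equality would give
$$v'\sim\Big(1-\frac\theta{1+\gamma}\Big)v(0)Y^{1+\gamma}>0$$
near $0$, which is impossible. Thus $\tilde M(0)>0$.

In the actual problem, $\tilde U=Y^\gamma v\,(1+O(\delta_1)+o(1))$ on $[R/L,R_0]$. Lemma 4 and Gronwall's inequality show that $(v,\tilde M)$ is close to the model there. This proves item 3. It also shows that $v$ and $M/\ell$ at $y=R$ lie between positive constants depending only on $\gamma$.

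The ratio $\psi(y,v)/\psi(y,1)$ lies between $1$ and $v$. So, continuing to the left, $\int_y^R U$ and $|M|$ are $O(\ell)$ as long as $v$ stays within a factor $2$ of its value at $R$. The variation of $v$ is then $O(\ell/\kappa)=o(1)$. This proves existence on $[0,R]$ and item 1. Item 2 follows from $M(0)=M(R)-\int_0^RU$. ∎

## 3. A two-species ramp

**Lemma 7.** *Let $\bar y>0$. On $[0,\infty)$, the function $\sqrt{(y-\bar y)_+}$ is a locally uniform limit of positive multiples of $U_2$, where $(U_1,U_2)$ ranges over positive solutions of (4) on $[0,\infty)$ with*
$$
P_1=\eta U_1+U_2,\qquad P_2=U_1+U_2,\qquad\eta>0,
$$
*which have positive defects and a positive limit of $y^\gamma U$.*

*Proof.* The scaling $U\mapsto\lambda^{-2}U(\lambda y)$ preserves the system, so one value of $\bar y$ suffices.

*Monotonicity.* For $\eta\ge0$, the derivative $A$ of $U\mapsto V$ has positive entries and positive determinant, so it is positive stable. Continue the tail solution of amplitude $c=(1-s,s)$, $0<s<1$, to the left. For large $y$ both $V_i'$ are negative.

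Suppose some $V_i'$ vanishes, and consider the largest such point. There $U'=A^{-1}V'$ gives $U_i'\ge0$. Hence $V_i''=\gamma U_i+yU_i'>0$, which is impossible. Therefore $V_i'<0$ and $0<yU_i<\theta M_i$.

It follows that the solution exists on $(0,\infty)$, with $|V_i'|\le\theta M_i(1)$ on $(0,1]$. Thus $V$ extends to $0$ and is continuous in $(s,\eta)$, locally uniformly on $[0,\infty)$. If $\eta>0$, Lemma 3 extends $U$ to $y=0$, and the same argument gives $\theta M_i(0)=-V_i'(0)>0$.

Put $\zeta=V_2-V_1=U_2^2-\eta U_1^2$. Since $U_1\le V_1/U_2$,
$$\zeta_+\le U_2^2\le\zeta_++\sqrt\eta\,V_1.$$
It therefore suffices to obtain the ramp with $\eta=0$, which we now assume. Then $U_2=\sqrt\zeta$ and $U_1=V_1/\sqrt\zeta$.

*Bounds.* The function $\mu_i=\theta y^{-\theta}M_i$ satisfies $\mu_i'=\theta y^{-1-\theta}V_i'$, and $U_i\le\mu_iy^{-\gamma}$. So for $y\ge1$,
$$
c_i\le\mu_i\le c_i+\theta y^{-1-\theta}V_i\le c_i+\theta\mu_i(\mu_1+\mu_2).
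$$
By continuity from infinity, $\mu_1+\mu_2<2$ and $\mu_i\le2c_i$ there. Hence $V_i(0)\le6c_i$. Integrating $-V_2'$ over $[1,2]$ gives $V_2(1)\ge s-2\sqrt{V_2(1)}$. Thus $\zeta(0)>0$ for $s$ near $1$.

*A trapping region.* Put
$$
m=M_1-M_2,\qquad q=m+\frac\zeta y,\qquad r=\frac{\zeta}{yq},\qquad E=\frac{V_1(0)^2\,y}{q^3}.
$$
Then $\zeta'=\theta m-ym'$ and $yq'=\theta q-(1+\theta)\zeta/y$. If $q(y_0)>0$, it follows that for $y\le y_0$,
$$
q(y)\ge q(y_0)(y/y_0)^\theta,\qquad E(y)\le E(y_0)(y/y_0)^{1-3\theta}.\tag{8}
$$
Also $yU_1/q\le\sqrt{E/r}$, and $yr'=\theta-(1+2\theta)r+(1+\theta)r^2-ym'/q$. Hence
$$
yr'\ge\theta/4-\sqrt{E/r}\qquad\text{when }0<r\le\theta/2.\tag{9}
$$

Let $O$ be the open set of those $s$ for which
$$q>0,\qquad E<\theta^3/32,\qquad r<\theta/2$$
hold at some point. By (8) and (9), these inequalities persist to the left of that point, so $\zeta(0)=0$. The bounds above, used at $y=1$, show that $O$ contains all small $s$. It contains no $s$ near $1$. So $O$ has a boundary point $s_*\in(0,1)\setminus O$, and $\zeta(0)=0$ for $s=s_*$.

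*The borderline solution.* For $s=s_*$ we have $m'=U_1-U_2>0$ near $0$. There $0<\zeta\le\theta ym$, so $0<m\le q\le2m$. By (8), we can choose $y_0$ in this region with $E<\theta^3/32$ on $(0,y_0]$. Since $s_*\notin O$, (9) gives $r>\theta/2$ on $(0,y_0]$. Thus
$$m'\le U_1\le Cq\,y^{-(1+3\theta)/2}.$$
So $(\log m)'$ is integrable at $0$, and $m_*:=m(0)>0$.

*Rescaling.* Take $s_k\in O$ with $s_k\to s_*$. For large $k$, $r_k$ crosses $\theta/2$ exactly once in $(0,y_0]$, at a point $y_k\to0$. The $\zeta_k$ are uniformly Lipschitz and vanish at $0$, so the $q_k$ are bounded. As above, $|m_k'|\le Cy^{-(1+3\theta)/2}$ on $[y_k,y_0]$. Hence $m_k(y_k)\to m_*$.

Along a subsequence, $\zeta_k(y_k\xi)/y_k\to\hat\zeta(\xi)$ locally uniformly, and $\hat\zeta(1)=\theta m_*/(2-\theta)$. On the component of $\{\hat\zeta>0\}$ containing $1$, we have $U_1=O(y_k^{-1/2})$ locally. Hence $\hat\zeta'=\theta m_*$ there. Therefore
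$$\hat\zeta=\theta m_*(\xi-\xi_0)\quad\text{for }\xi\ge\xi_0:=\frac{1-\theta}{2-\theta}.$$
By (8), $r_k(y_k\xi_0)\to0$ and $\sup_{(0,y_k]}E_k\to0$. Applying (9) at arbitrarily small fixed levels of $r$ shows that $r_k\to0$ uniformly on $(0,y_k\xi_0]$. So $\hat\zeta=\theta m_*(\xi-\xi_0)_+$, as required. ∎

## 4. Proof of Theorem 2

It suffices to take $n=16$. For larger $n$, replace one species by identical copies and divide its column of $a$ among them.

The sixteen species have the following tasks.

* Eight species carry two ramps. Left alone, they have positive defects.
* A pair $U_\pm$ uses the ramps to make $U_+$ almost vanish on an interval $[0,y_*]$.
* On that interval, $U_Q$ is almost constant and $U_S$ grows very fast.
* Four species $U_{D_j}$ form narrow spikes near $0$. These act on the first eight species and cancel their defects.

We first treat the feedback as a given forcing, and close the loop in Step 7.

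### Preparation

**The ramps.** For suitable positive $k_1,k_2,\bar y$, the function
$$P=k_1\sqrt{(y-1)_+}+k_2\sqrt{(y-\bar y)_+}$$
satisfies (7) on two disjoint intervals in $(0,\infty)$. For the first interval, take $y_0=1/2$ and $y_1=2$, then $k_1$ large, then $y_2$ large. For the second, take any $y_0$ beyond the first interval, then $\bar y$ large and $y_1=2\bar y$, then $k_2$ large, then $y_2$ large.

These strict inequalities persist under locally uniform approximation. So Lemma 7 gives two solutions such that a positive combination $\bar G$ of their second components satisfies (7) on both intervals. By Lemma 5(a), $\varphi[\bar G]>3\pi/2$. By Lemma 6 with $\alpha=0$, we can fix $\kappa_1>1$ with $\varphi[\kappa_1\bar G]<\pi/2$.

In each of the two solutions, replace each species by two identical twins. Replace its self-diffusion by the same coupling to its twin, and split its cross-diffusion equally between the other two species. We obtain two *blocks* of four species, each indexed by $i=0,\dots,3$. The matrix of a block is symmetric, with zero diagonal and positive off-diagonal entries. Its solution $(\bar U,\bar V,\bar M)$ satisfies
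$$\bar M_i(0)>0,\qquad \bar V_i<\sum_{k\ne i}\bar V_k.$$
Let $G$ be a nonnegative linear form in these eight species whose value on the block solutions is $\bar G$.

**The forcing.** We choose a small $\nu$, then a small $\varepsilon\le\nu$, and finally a small $\tau$. All estimates in Steps 1–6 are uniform in $\tau$, in the forcing and in the tuning parameters.

Let $F''=\gamma F+\xi F'$ with $F(0)=1$ and $F'(0)=0$. Comparison in the Riccati equation for $F'/F$ gives $\gamma\xi\le F'/F\le\xi$. Put $F_\nu(y)=F(y/\sqrt\nu)$, $\Theta_j=\nu^{-3j}$, $\sigma=\nu^{1/4}$, and
$$
\bar h_0=\frac1{F_\nu},\qquad\bar h_j=\frac{\Theta_j}{F_\nu+\Theta_j^2/F_\nu}\quad(j=1,2,3),\qquad w_j=\int_0^\infty\bar h_j,\qquad\bar g_j=\frac{\bar h_j}{w_j}.
$$
The interval where $\Theta_j\le F_\nu\le2\Theta_j$ has length at least $c\sqrt{\nu/|\log\nu|}$, so $w_j\ge\nu$. Also $\bar h_j\le1$, and $\bar h_j\bar h_k\le\Theta_j/\Theta_k\le\nu^3$ for $j<k$. For $y\ge\sigma$, Gaussian decay gives $\bar g_j\le\nu^2\langle y\rangle^{-2}$.

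Let $0\le\chi\le1$ be continuous, equal to $1$ on $[0,\sigma]$ and to $0$ beyond $2\sigma$. Let $X$ be the set of continuous $g=(g_0,\dots,g_3,g_*)$ with
$$
\tfrac12\chi\bar g_j\le g_j\le2\bar g_j+\nu^2\varpi,\qquad\tau^2\varpi\le g_*\le\varepsilon^2\varpi.\tag{10}
$$
It is closed and convex in the Fréchet space $C([0,\infty))^5$. For $g\in X$, $j\in\{0,\dots,3\}$ and $l\in\{0,\dots,3,*\}$,
$$
\tfrac13\le\int_0^\sigma g_j\le3,\qquad g_jg_l\le C\nu\ \ (l\ne j),\qquad g_l\le\nu\varpi\ \text{ on }[\sigma,\infty).\tag{11}
$$

Each of Steps 1–6 introduces tuning parameters in compact intervals, and one scalar condition per parameter. We show that each condition has opposite signs at the two ends of its interval. Each step assumes that the earlier conditions hold.

### Step 1. The blocks

For each block take $\beta\in[0,B]^4$, with $B$ fixed below, and add to $P_i$ the forcing
$$f_i=g_*+\sum_{j\ne i}\beta_jg_j.$$
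Take the tail solution with the original amplitude. By Lemmas 3 and 4, (11) and Gronwall's inequality, $U=(1+o(1))\bar U$ on $[\sigma,\infty)$ as $\nu\to0$. Moreover $(V,M)(\sigma)\to(\bar V,\bar M)(0)$.

While $V$ is close to $\bar V(0)$, we claim that
$$
U_i\le C(1+\max_kf_k),\tag{12}
$$
with $C$ independent of $B$. Indeed, suppose $U_i\ge1$. Then $U_k\le C/U_i$ for $k\ne i$, so $V_k\le a_{ki}U_iU_k+C(1+\max f)/U_i$. Summing and using symmetry gives
$$\sum_{k\ne i}V_k-V_i\le C(1+\max f)/U_i.$$
The left side is bounded below by a positive constant, which proves (12).

By (11) and (12), $\int U_i$ and $|M_i|$ are $O(1+B)$ on $[0,\sigma]$. So $V$ varies there by $O(\sigma(1+B))$. The solution therefore extends to $0$, with $V=\bar V(0)+o(1)$ on $[0,\sigma]$.

* If $\beta_i=0$, then $f_i=\max f$. Combining (12) with $U_i\le V_i/f_i$ gives $U_i\le C$. Hence $M_i(0)=\bar M_i(0)+o(1)>0$.
* If $\beta_i=B$, then $U_k\le C/(Bg_i)$ for $k\ne i$, and $f_i\le CB\nu/g_i$. For small $\nu$, division gives $U_i\ge cBg_i$ on $[0,\sigma]$, with $c$ independent of $B$. Fixing $B$ large gives $M_i(0)<0$.

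**We impose $M_i(0)=0$ for all eight species.**

### Step 2. A sign-changing solution

For $\kappa_z\in[1,\kappa_1]$ put
$$P_z=\kappa_zG+g_*+\sum_{j=0}^3g_j.$$
Let $(z,Z,m)$ be the tail solution $(U,V,M)$ of amplitude $1$ for this coefficient. On $[0,\sigma]$, (12) gives $G\ge c/(1+\max_j g_j)$, so $P_z\ge c$. Elsewhere $P_z=(1+o(1))\kappa_z\bar G$.

Thus $(Z,m)$ converges locally uniformly to the solution for $\kappa_z\bar G$ as $\nu\to0$, uniformly in $\kappa_z$. In particular, $\varphi[P_z]-3\pi/2$ has opposite signs at the two endpoints.

**We impose $\varphi[P_z]=3\pi/2$.** Then $m(0)=0$. Let $2y_*$ be the zero of $Z$. By (5) and (6), $|y^\gamma z-1|\le C(y^{-2}+\nu)$ for $y\ge C$. Every limit as $\nu\to0$ also has angle $3\pi/2$, so compactness of $[1,\kappa_1]$ gives
$$
c\le y_*\le C,\qquad Z\le-c\text{ on }[0,y_*],\qquad z\ge c\varpi\text{ on }[4y_*,\infty),\qquad|z|\le C\varpi.\tag{13}
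$$
In particular $c\le\int z_-\le C$, where $z_-=\max(-z,0)$.

Using (13), fix $\kappa_2$ so large that $\int_{4y_*}^{4Ny_*}y/(\kappa_2z)\,dy<1$. Then fix a large $R>4y_*$, independent of $\nu$. The tail errors that must be small below are at most $C(R^{-2}+\nu)$, with $C$ independent of $R$. Thus (6) and Lemma 6 will apply. Other constants may now depend on $R$.

In Steps 3–5, $o(1)$ refers to $\varepsilon\to0$ with $\nu$ fixed.

### Step 3. The pair $U_\pm$

Apply Lemma 6 with
$$\alpha=\varepsilon,\qquad\ell=t/\varepsilon,\qquad p=z+P_z/K,\qquad K=\ell^{(2+\gamma)/(1+\gamma)}.$$
Here $P_z/K=o(\varepsilon)\varpi$. Since $p_-\le\varepsilon\psi(y,v)\le p_-+\sqrt{\varepsilon v}$, we have $c\le\varepsilon\mathfrak m\le C$. So the defect has opposite signs at the ends of a fixed compact interval of values $t>0$. **We impose that it vanish.**

Let $(U_-,V_-,M_-)$ be $\varepsilon$ times this solution, and put
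$$(U_+,V_+,M_+)=(U_-+z,\ V_-+Z,\ M_-+m).$$
Both triples solve (4) with zero defect, and
$$
V_-=U_-(KU_++P_z),\qquad V_+=U_+(KU_-+P_z).
$$
On $[0,R]$ we have $U_-\le C$ and $U_+=\varepsilon v/U_--P_z/K$. On $[0,y_*]$ we have $U_-\ge p_-\ge c_\nu>0$. For $y\ge R$, Lemma 6 gives $U_-=o(1)\varpi$. Hence
$$
U_+\ge c\varepsilon\text{ on }[0,R],\qquad U_+\le C_\nu\varepsilon\text{ on }[0,y_*],\qquad U_+=z_++o(1)\varpi.\tag{14}
$$
In particular $U_+$ is positive.

### Step 4. The plateau $U_Q$

Apply Lemma 6 with $\alpha=\varepsilon$, $p=U_++g_*$ and $\ell=t'\varepsilon^{-1/2}$. We have $\psi\le\sqrt{v/\varepsilon}$, with asymptotic equality on $[0,y_*]$ by (14). So $c\le\sqrt\varepsilon\,\mathfrak m\le C$, and the defect again changes sign over a fixed interval of values $t'$. **We impose that it vanish.**

Call the solution $U_Q$ and put $Q=U_Q/U_Q(0)$. Then
$$
Q=1+o(1)\text{ on }[0,y_*],\qquad Q\le1+o(1)\text{ on }[0,R],\qquad Q=o(1)\varpi\text{ on }[R,\infty).\tag{15}
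$$

### Step 5. The growing species $U_S$

Consider the linear equation with
$$P_S=\nu Q+\kappa_SU_++g_*,\qquad\kappa_S\in[c_0\nu,\kappa_2],$$
where $c_0>0$ is small and fixed. By (14) and (15), $P_S=\nu+o(1)$ on $[0,y_*]$, and $P_S=(1+o(1))\kappa_Sz$ on $[R,\infty)$.

At $\kappa_S=c_0\nu$, Lemma 5(b) gives $\varphi[P_S]<\pi/2$. At $\kappa_S=\kappa_2$, Lemma 5(a) with $y_0=0$ and $y_1=4y_*$ gives $\varphi[P_S]\ge\pi/2$.

**We impose $\varphi[P_S]=\pi/2$.** The tail solution $U_S$ is then positive and has zero defect. Normalize it by $U_S(0)=1$. We claim that
$$
U_S=(1+o(1))F_\nu\text{ on }[0,y_*],\qquad U_S\ge e^{c/\nu}\varpi\text{ on }[y_*,\infty).\tag{16}
$$
The first statement is continuous dependence for the initial value problem. It gives $M(y_*)\ge e^{c/\nu}$. For the increasing function $F_\nu$, integration of (4) gives $V\ge\frac{1-\theta}2yM$. Hence $V(y_*)\ge y_*M(y_*)/3$ for our solution.

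For $y_*\le y\le4y_*$ it follows that
$$
V(y)\ge V(y_*)+y_*\big(M(y)-M(y_*)\big)-3\theta y_*M(y)\ge(\tfrac13-3\theta)\,y_*M(y),
$$
while $P_S\le C$. For $4y_*\le y\le R$,
$$
V(y)\ge\theta\int_y^\infty M(s)\exp\Big(-\int_y^s\frac{\xi\,d\xi}{P_S(\xi)}\Big)ds\ge c\kappa_SM(y_*),
$$
while $P_S\le C\kappa_S$. Division proves the second statement of (16) up to $R$, and (6) proves it beyond $R$.

### Step 6. The spikes

Put $c_S=R^\gamma U_S(R)$. For $j=0,1,2,3$ in turn, apply Lemma 6 with $\alpha=0$, $\ell_j=t_j\mathfrak m_j$, $t_j\in[1/C_1,C_1]$, and
$$
p_0=\frac{U_S+g_*}{c_S},\qquad p_j=\frac{U_S+g_*+\Theta_j^2h_0}{c_S}\quad(j\ge1).
$$
Here $U_{D_j}$ is the resulting solution and $h_j=\Theta_jU_{D_j}/(c_Sv_j(0))$. The defects have opposite signs at the endpoints. **We impose that they vanish.**

The following estimates are obtained first for $j=0$, which justifies the use of Lemma 6 for $j\ge1$. By (16), $\mathfrak m_j$ is comparable to $c_Sw_j/\Theta_j\ge e^{c/\nu}$. Items 1 and 3 of Lemma 6 then give, for small $\nu$ and then small $\varepsilon$,
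$$
\tfrac12\bar g_j<h_j/w_j<2\bar g_j\ \text{ on }[0,y_*],\qquad0<h_j/w_j\le e^{-c/\nu}\varpi\ \text{ on }[y_*,\infty).\tag{17}
$$

### Step 7. Closing the loop

There are sixteen parameters, which we rescale to $\mathbf t\in[0,1]^{16}$. Let $\mathcal Z\subset X\times[0,1]^{16}$ be the closed set where all sixteen conditions hold. On $\mathcal Z$ we have constructed, continuously in $(g,\mathbf t)$, sixteen positive solutions of (4) with zero defects and
$$
P_i=\sum_ja^0_{ij}U_j+\sum_l\pi_{il}\,g_l,\qquad a^0_{ij},\pi_{il}\ge0,\quad\pi_{i*}>0.
$$
For fixed $\nu$ and $\varepsilon$, these coefficients are bounded, the $\pi_{i*}$ are bounded below, and $C^{-1}\varpi\le U_i\le C\varpi$. For the upper bound on $U_S$, use $P_S\ge c\nu\varepsilon$ on $[0,R]$ and Gronwall's inequality. None of these bounds depends on $\tau$.

Regard $\mathcal L_j(U)=h_j/w_j$ as a linear form in $U$, with the normalizing constants as coefficients, and put $\mathcal L_*(U)=\tau\sum_iU_i$. For small $\tau$, (17) shows that $\mathcal L(U)$ satisfies (10) *strictly* at every point. Define
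$$a=a^0+\pi\mathcal L.$$
These matrices lie in a compact set of matrices with positive entries.

We have no modulus of continuity for the densities $U_i$. By (4), however, the products $V_i$ are locally equi-Lipschitz. They are also locally bounded above and below. We therefore divide again, using Lemma 3, and define $\hat U$ by
$$\hat U\,(a\hat U)=V.$$
Let $\mathcal T(g,\mathbf t)$ be the pointwise projection of $\mathcal L(\hat U)$ onto the intervals (10). Then $\mathcal T:\mathcal Z\to X$ is continuous with relatively compact image. By Dugundji's theorem [9], it extends continuously to $X\times[0,1]^{16}$, with values in a compact convex subset of $X$. (If $\mathcal Z$ were empty, take a constant map.)

Write the conditions as $E_k=0$, with $E_k\le0$ at $\mathbf t_k=0$ and $E_k\ge0$ at $\mathbf t_k=1$. Each $E_k$ is continuous on the closed set where the conditions of the earlier steps hold. Extend it by Tietze's theorem, first to its two faces with these signs, and then to the whole product.

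By the Schauder–Tychonoff theorem, the map
$$(g,\mathbf t)\mapsto\big(\mathcal T(g,\mathbf t),\ \operatorname{proj}_{[0,1]^{16}}(\mathbf t-E(g,\mathbf t))\big)$$
has a fixed point. The signs force $E=0$ there, so the fixed point lies in $\mathcal Z$.

At this point $\hat U=U$. Otherwise, at some $y$ we have $\delta=\max_i|\log(\hat U_i/U_i)|>0$, and then $|\log(\mathcal L_l(\hat U)/\mathcal L_l(U))|\le\delta$ for all $l$. The number $g_l$ is the projection of $\mathcal L_l(\hat U)$ onto an interval containing $\mathcal L_l(U)$ in its interior. So $|\log(\mathcal L_l(\hat U)/g_l)|<\delta$. Since $\pi_{i*}>0$, this gives $|\log((a\hat U)_i/P_i)|<\delta$ for every $i$. That contradicts $\hat U_i(a\hat U)_i=U_iP_i$.

Hence $g=\mathcal L(U)$ and $P=aU$. By Lemma 3, (4) is now a smooth ODE. Since all defects vanish, $U$ extends to a smooth even solution of (3).

### Step 8. The limit at infinity

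Let $\Omega=\max_i\omega_\infty(U_i)<\infty$. Positive linear combinations do not increase the largest $\omega_\infty$, so $\omega_\infty(g_l)\le\Omega$. Since $g_l\le\nu\varpi$ at infinity, the oscillation of $y^\gamma g_l$ at infinity is at most $\nu\Omega$. By (5), the eight block species have $\omega_\infty\le C\nu\Omega$.

In each later step, the forcing is a fraction $O(\nu)$ of the given coefficient at infinity. In Step 5 this uses $\varepsilon^2/\nu\le\nu$. By (6) and item 3 of Lemma 6, the bound $C\nu\Omega$ passes successively to $z$, $U_\pm$, $U_Q$, $U_S$ and the $U_{D_j}$. The constant is independent of $\nu,\varepsilon,\tau$.

Thus $\Omega\le C\nu\Omega$, and so $\Omega=0$. Hence $y^\gamma U$ has a positive limit, and Lemma 4 gives the derivative bounds. ∎

## 5. Proof of Theorem 1

We work with even functions on $\mathbb R/2\mathbb Z$. They correspond to the Neumann problem on $(0,1)$ and satisfy the Neumann condition at $\pm1$.

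By Lemma 3, the diffusion matrix of (1) is positive stable on $(0,\infty)^n$. Amann's theory [1] therefore gives, for smooth positive even data, a unique maximal smooth solution that depends continuously on the data in $H^1$. It continues as long as it stays bounded in $H^1$ and bounded away from zero.

We place the singularity at $t=0$. For $t<0$ put
$$
\lambda=\big((2+\gamma)|t|\big)^{1/(2+\gamma)}=e^{-s},\qquad\rho=\big(\lambda^2+\sin^2\tfrac{\pi x}2\big)^{1/2},\qquad\xi=\frac\lambda\rho,\qquad d\mu=\frac{dx}\rho.
$$
At fixed $x$ we have $\partial_s=\lambda^{2+\gamma}\partial_t$, $\partial_s\log\rho=-\xi^2$ and $\partial_s\xi=-\xi+\xi^3$.

By (3), $\bar u=\lambda^{-\gamma}U(x/\lambda)$ solves $\bar u_t=\Phi(\bar u)_{xx}$. Let $\chi$ be a smooth even cutoff, equal to $1$ for $|x|\le1/2$ and supported in $|x|<3/4$. Put $\tilde u=\chi\bar u+(1-\chi)(1,\dots,1)$.

Let $\Gamma$ be the reaction term in (1), and let $\mathcal R=(\Phi(\tilde u)+d\tilde u)_{xx}+\Gamma(\tilde u)-\tilde u_t$. By Theorem 2, $\tilde u_i$ is comparable to $\rho^{-\gamma}$, and
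$$
|\partial_x^k\tilde u|\le C_k\rho^{-\gamma-k},\qquad|\tilde u_t|\le C\rho^{-2-2\gamma},\qquad|\partial_x^k\mathcal R|\le C_k\rho^{-2-\gamma-k}.
$$
With $A=D\Phi(\tilde u)+\operatorname{diag}d$, the difference $h=u-\tilde u$ solves
$$
h_t=(Ah+\Phi(h))_{xx}+\Gamma(\tilde u+h)-\Gamma(\tilde u)+\mathcal R.
$$

### The weighted energy

The matrices $\rho^\gamma A$ lie in a compact set of positive stable matrices. Let $H$ solve $\rho^\gamma(HA+A^TH)=I$. Then $H$ is bounded and uniformly positive definite, with $|H_x|\le C/\rho$ and $|H_s|\le C\xi^2$. Define
$$
h_k=\rho^{k+\gamma-1/4}\partial_x^kh,\qquad S=|h_0|+|h_1|+|h_2|,\qquad\mathcal E=\sum_{k=0}^2\int e^\xi\,h_k\cdot Hh_k\,d\mu.
$$
Sobolev's inequality in the metric $d\mu$ gives $\|h_0\|_\infty+\|h_1\|_\infty\le C\mathcal E^{1/2}$. So, for a small fixed $\varepsilon_0$, the bound $\mathcal E\le\varepsilon_0$ implies $|h_i|\le\tilde u_i/2$ for each species $i$. It also allows the solution to be continued. It suffices to find a solution with $\mathcal E\le\varepsilon_0$ for all $s\ge s_0$.

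Assume $\mathcal E\le\varepsilon_0$, differentiate $\mathcal E$, and integrate the diffusion terms by parts once. The contributions are as follows.

* Derivatives of the weights give at most $\int(-c\xi+C\xi^2)S^2d\mu$.
* The principal terms give $-\sum_{k\le2}\int e^\xi\xi^{2+\gamma}|h_{k+1}|^2d\mu$.
* Commutators and reaction terms give at most $C\int\xi^{2+\gamma}S(S+|h_3|)\,d\mu$.
* The term $\Phi(h)$ gives at most $C\mathcal E^{1/2}\int\xi^{2+\gamma}(S+|h_3|)^2d\mu$, since each product in it has a factor with at most one derivative.
* The residual gives at most $C\lambda^{\gamma-1/4}\int\xi^{9/4}S\,d\mu\le C\lambda^{1/2}$.

Therefore
$$
\frac{d\mathcal E}{ds}\le\int\big[(-c\xi+C\xi^2)S^2-c\,\xi^{2+\gamma}|h_3|^2\big]d\mu+C\lambda^{1/2}.
$$

Let $\chi_1(x)=\chi(2x)$ on $[-1,1]$, extended by zero to $\mathbb R$, and put
$$w(y,s)=\lambda^\gamma(\chi_1h)(\lambda y,t).$$
Let $\mathcal H$ be the space of even functions in $L^2(\langle y\rangle^{-2}dy)$, with norm $\|\cdot\|$.

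The coefficient of $S^2$ above is negative outside a region $|x|\le R_1\lambda$. Inside that region, $d\mu$ is comparable to $dy$, and $|h_k|$ is comparable to $\lambda^{-1/4}|\partial_y^kw|$. Interpolation between $L^2$ and $H^3$ on $(-R_1,R_1)$ yields
$$
\frac{d\mathcal E}{ds}\le Ce^{s/2}\|w\|^2+Ce^{-s/2}.\tag{18}
$$

Moreover, with $B(y)=D\Phi(U(y))$,
$$
w_s=Lw+\mathcal N,\qquad Lw=(Bw)''-yw'-\gamma w,\qquad\|\mathcal N\|\le Ce^{-s/2}.\tag{19}
$$
Indeed, $\Phi(h)$ contributes $O(\lambda^{1/2}S)$ to $\mathcal N$. The linear diffusion, the reaction and the cutoff contribute $O(\lambda^{\gamma+1/4}S)$. The residual contributes $O(\lambda^\gamma)$. Finally, $\langle y\rangle^{-2}dy$ has finite mass and is at most $C\,d\mu$.

### The linear operator

**Lemma 8.** *The closure of $L$, defined on even $C_c^\infty$ functions, generates a $C_0$-semigroup on $\mathcal H$. There are $\alpha\in(\frac14,\frac12)$, $\alpha'<\alpha$ and a finite-rank spectral projection $\Pi$ such that*
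$$\|e^{sL}(I-\Pi)\|\le Ce^{-\alpha s}.$$
*On the range of $\Pi$ there is an inner product with $(L\zeta,\zeta)\ge-\alpha'|\zeta|^2$.*

*Proof.* Let $H_0$ solve $\langle y\rangle^\gamma(H_0B+B^TH_0)=I$. By Theorem 2, $H_0$ is bounded and uniformly positive definite, and $yH_0'\to0$ at infinity. We use the equivalent inner product $\langle v,w\rangle=\int v\cdot H_0w\,\langle y\rangle^{-2}dy$.

After integration by parts, $-yw'-\gamma w$ contributes a multiplier tending to $-\frac12-\gamma<-1$ at infinity. Hence, for some $R_2$,
$$
\langle Lw,w\rangle\le-\tfrac14\int\langle y\rangle^{-2-\gamma}|w'|^2-\langle w,w\rangle+C\int_{|y|\le R_2}|w|^2.
$$
Apply Poincaré's inequality on a fine partition of $[-R_2,R_2]$. This gives a finite-rank operator $\mathcal F$ with $\langle(L-\mathcal F)w,w\rangle\le-\langle w,w\rangle$.

For large $\Lambda$, the range of $\Lambda-L$ is dense. To see this, let $g$ be even, with $\langle y\rangle g\in L^2$, and let it annihilate the range. Then $g$ is smooth and
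$$B^Tg''+(yg)'-\gamma g=\Lambda g.$$
Test with $\chi(y/k)^2\langle y\rangle^2H_0^{-1}g$, and use $H_0^{-1}B^T+BH_0^{-1}=\langle y\rangle^{-\gamma}H_0^{-2}$. Letting $k\to\infty$ gives $\Lambda\int\langle y\rangle^2|g|^2\le C\int\langle y\rangle^2|g|^2$, so $g=0$.

The Lumer–Phillips theorem now gives generation and $\|e^{s(L-\mathcal F)}\|\le Ce^{-s}$. A compact perturbation of the generator preserves the essential growth bound, so that of $e^{sL}$ is at most $-1$. By the spectral decomposition of quasi-compact semigroups [10, §V.3], the spectrum in $\operatorname{Re}z\ge-\frac12$ consists of finitely many eigenvalues of finite multiplicity, and the complementary part of the semigroup is $O(e^{-s/2})$.

Choose $\alpha\in(\frac14,\frac12)$ so that no eigenvalue has real part $-\alpha$. Let $\Pi$ be the projection for the eigenvalues with real part greater than $-\alpha$. A Lyapunov inner product on its range gives the last assertion. ∎

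### Choice of the initial data

By density, there is a linear map $J$ from the range of $\Pi$ into the even $C_c^\infty$ functions with $\Pi J=I$. Take $s_0$ large and put $\lambda_0=e^{-s_0}$. For $\zeta$ in the closed unit ball of that range, prescribe
$$h|_{s=s_0}=\lambda_0^{\alpha-\gamma}(J\zeta)(x/\lambda_0).$$
Then $w(s_0)=e^{-\alpha s_0}J\zeta$ and $\mathcal E(s_0)\le Ce^{-(2\alpha-1/2)s_0}$.

Put $\zeta(s)=e^{\alpha s}\Pi w(s)$, and follow the solution while $\mathcal E\le\varepsilon_0$ and $|\zeta(s)|\le1$. By (19), Lemma 8 and Duhamel's formula, $\|w\|\le Ce^{-\alpha s}$. Since $\alpha>1/4$, (18) gives $\mathcal E\le\varepsilon_0/2$ if $s_0$ is large.

So the solution can leave this regime only through $|\zeta(s)|=1$. At such a time,
$$
\frac12\frac d{ds}|\zeta(s)|^2\ge\alpha-\alpha'-Ce^{-(1/2-\alpha)s}>0.
$$
The exit is transversal, and it is immediate if $|\zeta(s_0)|=1$. If every solution exited, the exit point would define a continuous retraction of the closed unit ball onto its boundary. This is impossible by Brouwer's theorem. (If $\Pi=0$, no exit can occur.)

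Hence some solution satisfies $\mathcal E\le\varepsilon_0$ for all $s\ge s_0$. It is smooth and positive, with $\tilde u_i/2\le u_i\le3\tilde u_i/2$ for all $t<0$. A translation in time gives (2). ∎
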